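\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\V}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\epsilon}
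\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Geometric local systems of rank two on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex curve. We show that the $\SL_2$-local systems of geometric origin on $X$ with prescribed eigenvalues at the punctures are exactly the images of the torsion points of finitely many algebraic tori. If $X$ is proper, only finitely many of them have infinite monodromy. This extends the description by torsion points, found by Lam--Litt for one choice of local monodromy on the projective line minus four points, to all curves, and settles the proper case of their finiteness question in rank $2$. The proof rests on an Ax--Lindemann type property of Fenchel--Nielsen twists.
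\end{abstract}

\maketitle

\section{Introduction}

Deligne \cite{Del}, generalizing a theorem of Faltings, proved that a smooth complex curve supports only finitely many $\Q$-local systems of geometric origin of each rank. With complex coefficients the trace field may have arbitrarily large degree, and finiteness can fail even when the local monodromy is fixed. Lam and Litt \cite{LL} showed that it fails in rank two on $\mathbb P^1\setminus\{0,1,\lambda,\infty\}$, for monodromy which is unipotent at three punctures and minus a unipotent at the fourth. In that case the local systems of geometric origin correspond to the torsion points of an elliptic curve (see also \cite{YZ}). They asked whether proper curves behave differently.

In this paper we treat rank two on an arbitrary curve, with arbitrary local monodromy. The description by torsion points holds in general, and proper curves do behave differently: an infinite family of local systems with infinite monodromy requires a puncture with local monodromy of infinite order.

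\subsection{Main results}
Let $X$ be a smooth connected complex curve with smooth compactification $\overline X$, and fix an integer $N\geq1$. Let $M$ be the variety of characters of representations $\pi_1(X)\to\SL_2$ whose eigenvalues at the punctures are $N$-th roots of unity. Let $\G\subset M(\Qbar)$ be the set of local systems of geometric origin, that is, those which on a dense open subset of $X$ are subquotients of the cohomology of a smooth proper family. After tensoring with a character of finite order, every rank two local system of geometric origin lies in $\G$ for some $N$.

\begin{theorem}\label{thm:tori}
There are finitely many algebraic tori $T_i$, possibly of dimension zero, and finite morphisms $\varphi_i\colon T_i\to M$ over $\Qbar$, such that
\[
\G=\bigcup_i\varphi_i(T_{i,\mathrm{tors}}).
\]
\end{theorem}

\begin{example}
In the situation of \cite{LL}, let $f\colon E\to\mathbb P^1$ be the double cover branched at the four punctures. The torus is $\operatorname{Hom}(\pi_1(E),\Gm)$, and $\varphi$ sends $\LL$ to the middle convolution $MC_{-1}(f_*\LL)$.
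\end{example}

Our second result shows that the Jordan blocks in this example cannot be avoided.

\begin{theorem}\label{thm:finite}
Only finitely many points of $\G$ have infinite monodromy group and local monodromy of finite order at every puncture. In particular, a smooth proper curve carries only finitely many $\SL_2$-local systems of geometric origin with infinite monodromy.
\end{theorem}

The restriction to infinite monodromy is needed because of cyclic and dihedral groups.

\begin{corollary}\label{cor}
\hfill
\begin{enumerate}
\item There is a number field $k$, depending only on $X$ and $N$, such that every point of $\G$ has its traces in a cyclotomic extension of $k$.
\item Let $X$ be proper. Up to isogeny, and in all dimensions together, there are only finitely many simple non-isotrivial abelian schemes over $X$ with multiplication by a totally real field of degree equal to the relative dimension.
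\end{enumerate}
\end{corollary}

The proofs go as follows. Let $Z\subset M$ be a subvariety in which $\G$ is dense. An auxiliary polynomial shows that, for most Galois conjugates of these points, the Hodge line bundle persists over the whole conjugate subvariety. So we have to understand algebraic families of flat bundles which are all unstable. The main step, Proposition \ref{prop:ends}, is that such a family stays unstable under twisting along certain simple closed curves, which can be read off from its behavior at infinity. Variations of Hodge structure form a compact set, so these curves cannot have hyperbolic monodromy. Their eigenvalues therefore have small height, and they turn out to be coordinates on a torus. Finally, a winding number argument shows that such a torus cannot exist on a closed surface unless the monodromy is virtually abelian.

\begin{remark}[Comparison with earlier work]\hfill
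\begin{enumerate}
\item Lam \cite{Lam} proved Theorem \ref{thm:finite} for proper curves of genus two, and suggested that it should hold in every genus. He also proved finiteness for four unipotent punctures on $\mathbb P^1$. In both cases there are only finitely many non-unitary variations of Hodge structure, whereas from genus three on they move in families. Landesman--Litt \cite{LaL} treat very general curves, and Lam--Landesman--Litt \cite{LLL} treat $\mathbb P^1$ with generic punctures. Those arguments deform the curve; ours is fixed and arbitrary.
\item Several of our tools are borrowed. Section \ref{sec:ab} is a version of the abelianization of Gaiotto--Moore--Neitzke \cite{GMN}. With dense rays it is due to Fenyes \cite{Fen}, following Bonahon \cite{Bon}; see also \cite{Betti}. Section \ref{sec:asymp} uses the steepest descent method of Deift--Zhou \cite{DZ}, and Section \ref{sec:twist} uses an induction in the style of Kontsevich--Soibelman \cite{KoS}. The link between compactness and non-hyperbolic simple closed curves appears in Deroin--Tholozan \cite{DT}. Lemma \ref{lem:aux} is in the spirit of Bombieri--Pila \cite{BP}, and small points on tori are applied to linear groups by Breuillard \cite{Bre}.
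\item We do not list the positive-dimensional tori which occur on punctured curves, our finiteness statements are not effective, and we prove nothing in higher rank.
\end{enumerate}
\end{remark}

\section{Preliminaries on Hodge theory and twists}

Write $\pi=\pi_1(X)$. A \emph{trace} is a function $\rho\mapsto\tr\rho(\gamma)$ with $\gamma\in\pi$. We assume that $X$ is hyperbolic, since otherwise $\pi$ is abelian and $\G$ consists of sums of torsion characters.

\subsection{Variations of Hodge structure}
Choose a finite cover $\overline Y\to\overline X$, of genus $g_Y$, whose ramification indices over the punctures are divisible by $N$. The pullback of $\rho$ has unipotent local monodromy; let $\mathscr E_\rho$ be its Deligne extension to $\overline Y$. For $d>0$, let $\Theta_d$ be the set of representations $\rho$ for which $\mathscr E_\rho$ has a line subbundle of degree at least $d\deg(\overline Y/\overline X)$. Let $\Theta_0$ consist of all $\rho$. These sets do not depend on $\overline Y$, because the Harder--Narasimhan filtration commutes with pullback.

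If $e\geq1$ and $\mathscr M$ is a line bundle of degree $g_Y-(g_Y+1)e$, then Riemann--Roch and a comparison of slopes give
\begin{equation}\label{eq:test}
\mathscr E_\rho\text{ has a line subbundle of degree}\geq e\iff H^0(\Sym^{g_Y+1}\mathscr E_\rho\otimes\mathscr M)\neq0.
\end{equation}
In particular $\Theta_d$ is closed and analytic.

Let $F_0\subset M(\R)$ be the set of unitary characters. For $d>0$, let $F_d$ be the set of characters of representations into $\SL_2(\R)$ which admit an equivariant holomorphic map to the upper half plane, with Hodge line bundle of degree $d\deg(\overline Y/\overline X)$. Thus $F=\bigcup F_d$ is the locus of polarizable complex variations of Hodge structure. The following is standard.

\begin{proposition}\label{prop:vhs}\hfill
\begin{enumerate}
\item Only finitely many $F_d$ are non-empty, and each is compact. No two of them meet the same connected component of $M(\R)$.
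\item A point of $F_d$ lies in $\Theta_d$, and in no $\Theta_{d'}$ with $d'>d$. If $d>0$, it has Zariski dense monodromy.
\item A point of $M(\C)$ lies in $\G$ if and only if its traces are algebraic integers and all its Galois conjugates lie in $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
The degree $d$ is proportional to the area of the period map. So the first sentence of (1) follows from the Schwarz lemma, Montel's theorem and dominated convergence. The area is also the Toledo invariant of the pullback of $\rho$. This invariant is continuous, takes discrete values when the boundary monodromy is unipotent, and vanishes on reducible representations \cite{BIW}. Its absolute value, extended by zero to $F_0$, is therefore locally constant on $M(\R)$.

In (2), the Hodge filtration is the Harder--Narasimhan filtration. If the monodromy is not Zariski dense, the variation splits on a finite cover and the period map is constant.

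The conditions in (3) are necessary by \cite{Del}. Conversely, if all conjugates are unitary then the monodromy is finite. Otherwise it is Zariski dense, and the local system is a summand of the cohomology of an abelian scheme \cite[\S9]{CS}.
\end{proof}

\subsection{Twists}\label{ss:twists}
A \emph{multicurve} $b$ consists of disjoint oriented simple closed curves $\delta_i\subset X$ with weights $h_i\in\Z_{>0}$. Suppose $\tr\rho(\delta_i)\neq\pm2$, and choose an eigenvalue $x_i$ of $\rho(\delta_i)$. Let $J_i$ be the flat involution along $\delta_i$ which is $1$ on the chosen eigenline and $-1$ on the other. For $g=(g_i)$ with $g_i\in\C^*$, the \emph{twist} $\tw_g\rho$ is obtained by cutting along each $\delta_i$ and regluing by $g_i^{J_i}$. We put
\[
\tw^b_w=\tw_{(w^{h_i})},\qquad x_b=\prod x_i^{h_i},\qquad \xi_b=\frac{d}{dw}\Big|_{w=1}\tw^b_w .
\]
The traces of $\tw^b_w\rho$ are Laurent polynomials in $w$.

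The vector $\xi_b$ comes from the class in $H^1_c(X,\operatorname{ad}\rho)$ which is Poincar\'e dual to $d\log x_b$, up to a universal constant \cite{Gol}. Let $Z\subset M$ be a subvariety whose general point is an irreducible representation. On a dense open subset of $Z$ the conjugacy classes at the punctures are locally constant, so tangent vectors to $Z$ also come from $H^1_c$. At such points, \emph{a linear relation among the vectors $\xi_b$ implies the same relation among the forms $d\log x_b|_Z$}.

\begin{lemma}\label{lem:path}
Let $d>0$, and let $\rho_t$ be a continuous path of representations into $\SL_2(\R)$, obtained from $\rho_0\in F_d$ by twisting. If every $\rho_t$ lies in $\Theta_d$, then every $\rho_t$ lies in $F_d$.
\end{lemma}

\begin{proof}
The set of $t$ with $\rho_t\in F_d$ is closed. We show that it is open, say at $t=0$. The Hodge line is the only rank one subsheaf of $\mathscr E_{\rho_0}$ of its degree or more. So the subbundles of $\mathscr E_{\rho_t}$ provided by $\Theta_d$ converge to it. They define equivariant holomorphic maps $f_t$ to $\mathbb P^1$, and we must check that these take values in the upper half plane. Away from the punctures this follows by continuity. Near a puncture of $\overline Y$ the local system does not depend on $t$, and
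$f_t=\frac{c}{2\pi i}\log z+h_t(z)$,
where $c\geq0$, $h_0$ is holomorphic, and $h_t\to h_0$ uniformly. So it holds there too.
\end{proof}

\section{Abelianization on a translation surface}\label{sec:ab}

\subsection{Rays and data}
Let $\omega\neq0$ be a holomorphic one-form on a compact Riemann surface $\overline Y$, whose real part has rational absolute periods. Let $S$ be a non-empty finite set containing its zeros, and put $Y=\overline Y\setminus S$. Let $a,a'\in H^1(\overline Y,S;\R)$ be the classes of $\re\omega$ and $\im\omega$, and let $s$ denote a local primitive of $\re\omega$. Let $V$ be the smallest rational subspace containing $a$ and $a'$, and let
\[
A=\exp(V_\C)\subset H^1(\overline Y,S;\C^*).
\]
This is an algebraic torus, and $\exp(i\R a+i\R a')$ is dense in its maximal compact subgroup.

Fix a triangulation by saddle connections, and represent each $c\in V$ by the closed form which is constant on each triangle. Set
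\[
\mathcal C=\{c\in V: a\wedge c>0\text{ on every triangle}\}.
\]
This is an open convex cone containing the line $a'+\R a$. For $c\in\mathcal C$, the form $a+ic$ is a translation structure. We call its horizontal lines \emph{$c$-leaves}. From a point of $S$ of cone angle $2\pi n$ there issue $2n$ of them, the \emph{rays}. These are alternately \emph{positive} and \emph{negative}, according as $s$ increases or decreases along them. We call $c$ \emph{generic} if it lies on no rational hyperplane of $V$. In that case the rays are infinite and disjoint.

\begin{definition}
A \emph{datum} $D$ consists of a rank one local system $\LL$ on $Y$, trivialized at a fixed vertical tangential base point at each $p\in S$, together with a flat section $\nu_r$ of $\LL^2$ (resp.\ $\LL^{-2}$) near the origin of each positive (resp.\ negative) ray $r$. We view $\nu_r$ as a nilpotent endomorphism of $\LL\oplus\LL^{-1}$. Cutting a punctured disc about $p$ along the rays from $p$ and regluing by the \emph{jumps} $1+\nu_r$ gives a local system, and we require its monodromy to be unipotent.
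\end{definition}

Each component of $\{s\neq s(p)\}$ near $p$ contains exactly one ray from $p$, so this notion does not depend on $c$. Data form an affine variety $\D$, which we give its reduced structure. A change of the trivializations is a \emph{gauge transformation}. The group $H^1(\overline Y,S;\C^*)$ acts on $\D$ by tensor product.

For generic $c$, let $\V^c(D)$ be obtained from $\LL\oplus\LL^{-1}$ by inserting the jumps along the whole length of the rays. Transport along a transversal is now an infinite ordered product, and it converges absolutely if each $\nu_r$ decays exponentially along $r$. Since the rays cross a small disc in disjoint chords, $\V^c(D)$ is then an $\SL_2$-local system on $Y$, with unipotent local monodromy.

\subsection{Adapted local systems}
Put $\eps=e^{-\tau}$. Let $\Lambda$ be the ring of series $\sum c_\kappa\eps^\kappa$, with exponents in a closed discrete subset of $\R_{\geq0}$, which converge absolutely for $\re\tau\gg0$. A \emph{chart} is either a small flat disc in $Y$, or a small sector at some $p\in S$ formed by two consecutive components of $\{s\neq s(p)\}$ and the vertical segment between them.

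\begin{definition}
An \emph{adapted local system} is an $\SL_2(\Lambda[1/\eps])$-local system on $Y$ with unipotent local monodromy, equipped with a lattice in each fiber, subject to the following condition. The surface $Y$ is covered by finitely many charts, on each of which there is a flat basis $e_+,e_-$ of determinant one such that the lattice at $y$ is
$\Lambda\eps^{-s(y)}e_+\oplus\Lambda\eps^{s(y)}e_-$.
\end{definition}

\begin{lemma}\label{lem:ab}
Let $c$ be generic. For $D\in\D(\Lambda)$, the local system $\V^c(\eps^aD)$ is adapted. Conversely, every adapted local system has this form. The datum $D$ is unique up to gauge, and depends $\eps$-adically continuously on the transition matrices. The same holds for formal series with coefficients in a reduced $\C$-algebra, compatibly with specialization.
\end{lemma}

\begin{proof}
For the first assertion, use the lattices given by the $\Lambda$-local system $\LL\oplus\LL^{-1}$ of $D$. After multiplication by $\eps^a$, the jump at distance $\ell$ along a ray is $1+O(C^\ell\eps^{2\ell})$, where distance is measured by $s$. So the ordered products converge and preserve the lattices.

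Conversely, start from an adapted local system. Choose $\delta>0$ so that every rectangle in $Y$ with sides at most $3\delta$ lies in one of the charts. Divide a $c$-leaf into segments of length $\delta$, and use for each segment a chart which also contains its two neighbors. In the bases $\eps^{\mp s}e_\pm$, the transition matrices at the division points are uniformly bounded and diagonal modulo $\eps^{2\delta}$, while transport along a segment is $\operatorname{diag}(\eps^\delta,\eps^{-\delta})$. Hence backward transport contracts the lines near $e_+$ by a factor $O(\eps^{2\delta})$.

It follows that every forward half-leaf carries a unique decaying flat line $L_+$, and every backward half-leaf a unique decaying flat line $L_-$. These lines split the lattice. Two half-leaves which bound a thin rectangle of length $\ell$ give lines that differ by $O(C^\ell\eps^{2\ell})$.

Across a positive ray $r$, the line $L_+$ is continuous, and $L_-$ has two one-sided limits. These differ by a unique unipotent $1+\nu_r$ fixing $L_+$. It is flat along $r$. It is integral at the origin of $r$, since the lines attached to consecutive rays split the lattice there. Negative rays are treated symmetrically.

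The initial segments of length $\ell$ of the rays cut a short transversal into $O(\ell)$ intervals, and on each of them $L_\pm$ vary by $O(C^\ell\eps^{2\ell})$. Letting $\ell\to\infty$, we see that undoing all the jumps leaves a flat connection which preserves $L_+$ and $L_-$. We define $\LL$ by $L_+=\eps^a\LL$. This construction inverts the first one, and the same estimates give the remaining assertions.
\end{proof}

\section{Computing the underlying vector bundle}\label{sec:asymp}

Fix $e\geq1$. We say that a local system on $Y$ with unipotent local monodromy \emph{lies in $\Theta$} if its Deligne extension has a line subbundle of degree at least $e$. For a local system over $\Lambda[1/\eps]$, this is to hold for all $\tau$ with $\re\tau\gg0$. We will translate this into a condition on data which is invariant under $A$.

\subsection{Equations for $\Theta$}
For $|\phi|<\pi/2$, put $c_\phi=\im(e^{-i\phi}\omega)\in\mathcal C$ and $\V^\phi=\V^{c_\phi}$. Call $\phi$ \emph{admissible} if there is $C$ such that $|c_\phi(\gamma)|\geq C^{-1}\|\gamma\|^{-C}$ for all $\gamma\in H_1(\overline Y,S;\Z)$ with $\omega(\gamma)\neq0$. Almost every $\phi$ is admissible, and then $c_\phi$ is generic. For a sufficiently large constant $R_\phi$, put
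\[
\Omega_\phi=\{\lambda\in\C:\re(\lambda e^{i\phi})>|\lambda|^{1/2}+R_\phi\}.
\]

A function of a large real variable $\lambda$, with values in a Banach space, is \emph{Gevrey} if it has an asymptotic expansion in some $\lambda^{-1/n}$ whose remainder at order $\lambda^{-\kappa}$ is at most $C^{\kappa+1}\kappa^\kappa\lambda^{-\kappa}$. This class is closed under composition with holomorphic maps.

\begin{proposition}\label{prop:equations}
Every point of $\D(\C)$ has a neighborhood $U$ on which there are holomorphic maps $G^\phi\colon\Omega_\phi\times U\to\C^m$, one for each admissible $\phi$, with the following properties. All estimates are uniform on $U$.
\begin{enumerate}[(a)]
\item $G^\phi$ has polynomial growth in $\lambda$, and vanishes exactly where $\V^\phi(e^{-\lambda\omega}D)$ lies in $\Theta$.
\item For real $\lambda$, up to an exponentially small error, $G^\phi$ is a finite sum, independent of $\phi$, of terms
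\[
\lambda^{\beta_0(D)}\,Q\big(\lambda;\lambda^{-\beta_1(D)},\dots,\lambda^{-\beta_k(D)},D\big).
\]
Here the $\beta_j$ are holomorphic and locally constant on $A$-orbits, $\re\beta_j>0$ for $j\geq1$, and $Q(\lambda;\cdot)$ is Gevrey with values in the bounded holomorphic functions on a neighborhood of $\{0\}\times U$.
\item Given $\phi$ and $L>0$, for all admissible $\phi'$ close enough to $\phi$ we have
\[
G^{\phi'}=\chi\,G^\phi+O(e^{-L|\lambda|})\qquad\text{for }|\arg\lambda+\phi|\leq\pi/4,
\]
where $\chi=1+o(1)$ is a scalar function, holomorphic in $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Multiplying $D$ by $e^{-\lambda\omega}$ does not change the holomorphic line bundle underlying $\LL$. It multiplies $\nu_r$ by $\exp(\mp2\lambda\int\omega)$, where the integral is taken along $r$ from its origin. So we must solve a Riemann--Hilbert problem whose jumps are small except near $S$.

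\emph{Step 1: the local model.} Near $p\in S$, write $\omega=d(z^n)$ and $\zeta=\lambda^{1/n}z$. Let $l$ be the flat section of $\LL$ given by the trivialization, and choose $\alpha=\alpha_p(D)$ holomorphic so that $z^\alpha l$ is single valued. In the basis $(\zeta^\alpha l,\zeta^{-\alpha}l^{-1})$, the jumps on the initial segments of the $2n$ rays from $p$ are elementary matrices with entries $\mathrm{const}\cdot\zeta^{\mp2\alpha}e^{\mp2\zeta^n}$. These do not involve $\lambda$. Placed on the half-lines $\zeta^n\in\R$, they define a flat bundle on $\C^*$ with unipotent monodromy.

The jumps are $1+O(e^{-|\zeta|^n})$ at infinity. By the theorems of Malgrange--Sibuya and Ramis--Sibuya \cite{BV,Sib}, the bundle therefore has a frame $1+O(1/\zeta)$ near $\infty$, holomorphic in $D$, with an expansion whose remainder at order $\zeta^{-j}$ is at most $C^{j+1}j^{j/n}|\zeta|^{-j}$. Together with the Deligne extension at $0$, this gives a family of bundles on $\mathbb P^1$. If $U$ is small, the family becomes trivial after a modification at $0$.

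Fix an integer $k>2|\re\alpha|+2$. Multiplying a trivialization by a suitable matrix of polynomials in $1/\zeta$, we get a frame $H(\zeta)=1+O(\zeta^{-k})$ on all of $\C^*$, of determinant one, with an expansion of the same kind. Its matrix $P(\zeta)$ in a Deligne frame at $0$ is meromorphic. With $J=\operatorname{diag}(1,-1)$, we use the frame
\[
\widetilde H=\lambda^{\alpha J/n}\,H(\lambda^{1/n}z)\,\lambda^{-\alpha J/n},
\]
written in the basis $(z^\alpha l,z^{-\alpha}l^{-1})$ and continued analytically so that its jumps lie on the $c_\phi$-rays. For $\lambda\in\Omega_\phi$, this continuation only crosses regions where the jumps decay. So $\widetilde H\to1$ uniformly away from $z=0$, and $\widetilde H$ and its derivative are $O(|\lambda/z|^C)$.

\emph{Step 2: the remaining jumps.} Cover $\overline Y$ by finitely many discs $B$, namely disjoint discs about the points of $S$ and flat discs whose closures avoid $S$. Use the frame $\widetilde H$ on the former, and flat sections of $\LL^{\pm1}$ on the latter. In a slightly larger disc, the remaining jumps $1+\nu_j$ lie on countably many disjoint chords. Multiply each $\nu_j$ by a fixed cutoff function equal to $1$ near $\overline B$.

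Suppose a chord lies at flat distance $\ell$ along its ray. Then $\ell$ is bounded below, and by admissibility the chord stays at distance at least $C^{-1}\ell^{-C}$ from $S$. Hence
\[
\|\nu_j\|_{C^{1/2}}\leq|\lambda|^C\,C^{\ell+1}\exp\big(-2\ell\re(\lambda e^{i\phi})\big).
\]
Boundedly many chords have $\ell$ in any unit interval, so on $\Omega_\phi$ the sum of these norms is $O(e^{-c\re(\lambda e^{i\phi})})$ for some $c>0$. The chords are Lipschitz graphs with uniform constants. So their Cauchy transforms $\mathscr C_j$ map compactly supported $C^{1/2}$ functions to functions which are $C^{1/2}$ on each side, with uniform bounds. The equation
\[
m_B=1+\sum_j\mathscr C_j(\nu_jm_{B,-})
\]
is therefore solved by a Neumann series, holomorphically in $(\lambda,D)$, and $m_B=1+O(e^{-c\re(\lambda e^{i\phi})})$. This solution is the uniform limit of the solutions for finitely many chords. For a disc about $p$, the Taylor series at $p$ of these approximations converge coefficientwise to a series $\widehat m$, whose coefficients obey the same estimate.

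\emph{Step 3: the equations.} The corrected frames $m_B$ and $\widetilde Hm_B$ are holomorphic frames of $\V^\phi(e^{-\lambda\omega}D)\otimes\mathscr O_Y$. They define an extension $\mathscr E'$ of this bundle to $\overline Y$. Its transition cocycle $g$ is uniformly close to a fixed diagonal cocycle $g_0$. A section with coordinate vector $f$ near $p$ lies in the Deligne extension $\mathscr E$ exactly when
\begin{equation}\label{eq:polar}
P(\lambda^{1/n}z)\,\lambda^{-\alpha J/n}\,\widehat m\,f
\end{equation}
has no pole. Indeed, this is clear for finitely many chords, and passes to the limit because the pole orders are bounded.

With $\mathscr M$ as in \eqref{eq:test}, choose $k'$ so large that
$\mathscr F=\Sym^{g_Y+1}\mathscr E'\otimes\mathscr M(k'S)$
contains $\Sym^{g_Y+1}\mathscr E\otimes\mathscr M$, and has no $H^1$ when $g=g_0$. Then $H^0(\mathscr F)$ has a basis which is a holomorphic function of $g$ on a neighborhood of $g_0$ in the Banach space of all bounded holomorphic cochains. To see this, compose the \v Cech differential on $L^2$ cochains with the orthogonal projection onto its image at $g_0$. The result is surjective for $g$ near $g_0$, and for a cocycle its kernel is $H^0(\mathscr F)$ by Riemann--Roch.

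In this basis, $H^0(\Sym^{g_Y+1}\mathscr E\otimes\mathscr M)$ is the kernel of a finite matrix, which records the polar parts of the symmetric power of \eqref{eq:polar}. Add zero rows, if necessary, so that it has at least as many rows as columns. Let $G^\phi$ be its vector of maximal minors. This proves (a).

\emph{Step 4: asymptotics.} For real $\lambda$, the corrections $m_B$ and $\widehat m$ are exponentially close to $1$. The matrix $\widetilde H$ is Gevrey once the factors $\lambda^{-(k-1\pm2\alpha)/n}$ in its off-diagonal entries are treated as independent variables. The other terms of \eqref{eq:polar} contribute polynomials in $\lambda^{\pm1/n}$ and $\lambda^{\pm\alpha/n}$. Since $A$ does not change the local monodromy of $\LL$, this proves (b).

For (c), we may discard all chords beyond some fixed distance along the rays, at the cost of an error $O(e^{-L|\lambda|})$. If $\phi'$ is close to $\phi$, rotating the remaining segments from direction $\phi$ to direction $\phi'$ sweeps out disjoint thin wedges. Multiplication by the analytically continued jumps on these wedges converts the frames for $\phi$ into frames for $\phi'$. They differ from the frames constructed directly for $\phi'$ by holomorphic matrices $1+o(1)$ on the discs. Thus, up to the stated error, the two finite matrices describe the same linear map in two bases, which differ by a matrix $1+o(1)$. Its determinant is $\chi$.
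\end{proof}

\subsection{Invariance under the torus}

\begin{proposition}\label{prop:W}
There is a closed analytic subset $\W\subset\D(\C)$, invariant under $A$ and under gauge transformations, with the following property. For admissible $\phi$ and $D\in\D(\Lambda)$, the local system $\V^\phi(\eps^aD)$ lies in $\Theta$ if and only if $D(\tau)\in\W$ for $\re\tau\gg0$.
\end{proposition}

\begin{proof}
Let $\W$ be the set of $D\in\D(\C)$ such that $\V^\phi(\eps^atD)$ lies in $\Theta$ for all $t\in A$ and all admissible $\phi$. It has the required invariance. The local system $\V^\phi(e^{-\tau a+v}D)$ is holomorphic in $(\tau,v)\in\C\times V_\C$ on the connected set $\re\tau>C(1+\|\re v\|)$, with $C$ locally uniform in $D$. By analytic continuation, $\W$ is locally cut out by the equations $G^\phi(\lambda,tD)=0$, for all $\phi$, all $\lambda$ and all $t\in A$ near $1$. Analytic continuation in $\tau$ also gives the ``if'' direction.

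Conversely, suppose that $\V^{\phi_0}(\eps^aD)$ lies in $\Theta$ for one admissible $\phi_0$. Apply Proposition \ref{prop:equations} at the limit point of $D(\tau)$. For $t\in A$ near $1$, expand
\[
G^\phi(\lambda,tD(\tau))=\sum_\ell G^\phi_\ell(\lambda,t)\,e^{-\ell\tau}.
\]
We must show that all the coefficients vanish. If not, let $\ell$ be the least exponent such that $G^\phi_\ell\not\equiv0$ for some $\phi$.

By (b), for real $\lambda$ there is an asymptotic expansion
\[
G^\phi_\ell(\lambda,t)\sim\sum_{\kappa,j}g_{\kappa,j}(t)\,\lambda^{-\kappa}(\log\lambda)^j .
\]
It is independent of $\phi$, its exponents $\kappa\in\C$ are independent of $t$, and it has finitely many terms with $\re\kappa$ below any bound. If the terms with $\re\kappa<K$ are removed, the remainder is at most $\lambda^C(CK/\lambda)^K$.

\emph{The expansion vanishes.} Take $\tau=\lambda+i\mu$ with $\lambda,\mu$ real. Then $e^{-\tau a}=e^{-\lambda\omega}t$, where $t=e^{i(\lambda a'-\mu a)}$. Whenever this $t$ is near $1$, our hypothesis gives $G^{\phi_0}(\lambda,tD(\tau))=0$. By the minimality of $\ell$, the value $G^{\phi_0}_\ell(\lambda,t)$ is then exponentially small.

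Now fix $t_0\in\exp(iV)$ near $1$. For every neighborhood of $t_0$, the set of $\lambda$ for which some $\mu$ puts $t$ in that neighborhood has bounded gaps, by density and compactness. Consider the terms of largest size in the expansion. After division by a common factor, they have the form $\sum_jg_j(t)\lambda^{i\theta_j}$ with distinct real $\theta_j$. The functions $\lambda^{i\theta_j}$ are asymptotically constant across bounded gaps. So $\sum_jg_j(t_0)\lambda^{i\theta_j}\to0$, which forces every $g_j(t_0)$ to vanish. Since the $g_j$ are holomorphic, they vanish identically, and hence so does the whole expansion. Taking $K$ to be a small multiple of $\lambda$, we find that for fixed $t$ each function
\[
f_\phi(\lambda)=G^\phi_\ell(\lambda,t)
\]
is exponentially small on the positive real axis.

\emph{The functions vanish.} Suppose that $f_\phi=O(e^{-\kappa\re(\lambda e^{i\phi})})$ on one half-line with $|\arg\lambda+\phi|<\pi/2$. Then
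\[
f_\phi(\lambda)\exp\big(\kappa\lambda e^{i\phi}-(\lambda e^{i\phi})^{2/3}\big)
\]
is bounded on that half-line and on $\partial\Omega_\phi$. The half-line cuts $\Omega_\phi$ into two parts, each contained in a sector of angle less than $\pi$. By the Phragm\'en--Lindel\"of theorem, the function is bounded on all of $\Omega_\phi$.

Let $\kappa(\phi)$ be the supremum of the $\kappa$ such that $f_\phi=O(e^{-\kappa|\lambda|})$ for $\arg\lambda=-\phi$. We have just seen that $\kappa(\phi)>0$. Suppose it is finite. Apply (c) with $L=2\kappa(\phi)$ and some $\phi'\neq\phi$. By the minimality of $\ell$, we get $f_{\phi'}=(1+o(1))f_\phi+O(e^{-L|\lambda|})$. Using this first for $\arg\lambda=-\phi$ and then for $\arg\lambda=-\phi'$ gives
\[
\kappa(\phi')\geq\frac{\kappa(\phi)}{\cos(\phi-\phi')},\qquad
\kappa(\phi)\geq\frac{\min(\kappa(\phi'),L)}{\cos(\phi-\phi')}>\kappa(\phi).
\]
So $\kappa(\phi)=\infty$. The map $\zeta\mapsto e^{-i\phi}(\zeta+\zeta^{2/3})$ sends a right half plane into $\Omega_\phi$. A holomorphic function of polynomial growth on a right half plane, decaying faster than every exponential on the real axis, is zero. Thus $f_\phi=0$ for all $\phi$ and $t$, contrary to the choice of $\ell$.
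\end{proof}

\section{Twisting preserves instability}\label{sec:twist}

\subsection{Wall-crossing}
Let $b\in\mathcal C$ be an integral class. The complement of the singular $b$-leaves is a union of cylinders. Their cores $\delta_i$, oriented by $s$ and weighted by the heights $h_i$ of the cylinders, form a multicurve which is Poincar\'e dual to $\pm b$. We denote it again by $b$.

Let $\V$ be adapted. By the contraction argument in Lemma \ref{lem:ab}, the monodromy along $\delta_i$ has two eigenlines which split the lattices, and one eigenvalue $x_i$ has a pole at $\eps=0$. We twist using these eigenvalues. Every $\tw_g\V$ is again adapted.

\begin{proposition}\label{prop:twist}
If an adapted local system $\V$ lies in $\Theta$, then so does $\tw^b_w\V$, for every integral $b\in\mathcal C$ and every $w\in\C^*$.
\end{proposition}

\begin{proof}
Fix an admissible $\phi_0$. For generic $c$, Lemma \ref{lem:ab} applied to the universal datum gives a formal transformation $\Psi^c$ of $\D$ with
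\[
\V^c(\eps^aD)\simeq\V^{\phi_0}(\eps^a\Psi^cD).
\]
We fix the gauge by asking that the new trivializations of $\LL$ project to the old ones. Modulo positive powers of $\eps$, a datum is read off from the transition matrices independently of $c$. So $\Psi^c$ is the identity at $\eps=0$, and $\log\Psi^c=\sum_{\ell>0}\eps^\ell\eta^c_\ell$ for algebraic vector fields $\eta^c_\ell$ on $\D$. We need four properties.

\begin{enumerate}[(i)]
\item \emph{The exponents $\ell$ lie in a discrete set independent of $c$.} In the construction, an upper triangular entry at $y$ carries a factor $\eps^{2(s(y)-s(p))}$, and a lower triangular entry a factor $\eps^{2(s(p')-s(y))}$, for paths joining $y$ to points $p,p'\in S$. These enter $\Psi^c$ only in upper--lower pairs, or with $y\in S$. So $\ell$ is a sum of positive values of $2a$ on paths with endpoints in $S$. Such values form a discrete set, since the absolute periods of $a$ are rational.

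\item \emph{The field $\eta^c_\ell$ is a finite sum of $A$-eigenvectors $\eta^c_{\ell,\gamma}$, whose weights $\gamma\in V^*$ satisfy $|\gamma(a)|=\ell$.} Indeed, the construction depends only on $\eps^aD$, so it commutes with $(\eps,D)\mapsto(e^u\eps,e^{-ua}D)$.

\item \emph{Modulo any $\eps^L$, the map $\Psi^c$ is constant on the chambers of a locally finite arrangement of rational hyperplanes in $\mathcal C$.} To this order, only initial segments of the rays of locally bounded length matter. As $c$ varies, these move by an isotopy preserving $s$, until a saddle connection of bounded length becomes horizontal.

\item \emph{Given $b$ and $L$, if $c$ is close enough to $b$, then $\tw^b_w$ acts on $\phi_0$-data by $\Psi^c\circ w^b\circ(\Psi^c)^{-1}$, modulo $\eps^L$ and gauge.} For such $c$, the initial segments in (iii) miss the cores $\delta_i$. Along the cores, $\LL\oplus\LL^{-1}$ then agrees to high order with the decomposition into eigenlines. Tensoring $\LL$ with $w^b$ amounts to cutting and regluing along the cores, which is the twist. (We choose the sign convention for twists accordingly.)
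\end{enumerate}

Let $\mathfrak h$ be the Lie algebra of algebraic vector fields on $\D$ which preserve the ideal of $\W$. It contains the fields $\partial_v$ for $v\in V$, and all multiples of infinitesimal gauge transformations by functions. It is stable under $A$, and so is graded by weights. By Proposition \ref{prop:W}, the map $\Psi^{c_\phi}$ preserves $\W$ for admissible $\phi$. Thus $\eta^{c_\phi}_\ell\in\mathfrak h$.

We claim that $\eta^c_\ell\in\mathfrak h$ for all generic $c$. If not, then by (i) there is a least $\ell$ for which this fails for some $c$. Take $L>\ell$. Modulo $\mathfrak h$, the coefficient of $\eps^\ell$ in $\Psi^c_*\partial_b$ is
\[
\pm[\eta^c_\ell,\partial_b]=\pm\sum_\gamma\gamma(b)\,\eta^c_{\ell,\gamma}.
\]
Let $c,c'$ lie in adjacent chambers, and let $b$ be an integral point on the wall between them. By (iii) and (iv),
\[
\gamma(b)\big(\eta^c_{\ell,\gamma}-\eta^{c'}_{\ell,\gamma}\big)\in\mathfrak h.
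\]
Unless the wall lies in $\ker\gamma$, we can choose $b$ with $\gamma(b)\neq0$. So the class of $\eta^c_{\ell,\gamma}$ modulo $\mathfrak h$ is constant on each of the two convex sets $\mathcal C\cap\{\pm\gamma>0\}$. By (ii) we have $\gamma(a)\neq0$, so both sets meet the line $a'+\R a$ and contain admissible $c_\phi$. The class is therefore zero, which proves the claim.

Now write $\V=\V^{\phi_0}(\eps^aD)$, so that $D$ lies in $\W$. By the claim and (iv), the datum of $\tw^b_w\V$ satisfies the equations of $\W$ modulo every power of $\eps$. It is convergent, so it lies in $\W$, and Proposition \ref{prop:W} applies.
\end{proof}

\subsection{Algebraic families}\label{ss:ends}
Let $Z\subset M$ be an irreducible subvariety over $\Qbar$ whose general point is an irreducible representation. For $\sigma\in\operatorname{Gal}(\Qbar/\Q)$, let $d_\sigma$ be the largest $d$ such that $\Theta_d$ contains all the irreducible representations in $Z^\sigma(\C)$. Fix an algebraic closure $\mathbb F$ of $\Qbar(Z)$. An \emph{end} of $Z$ is a valuation of $\mathbb F$, divisorial on $\Qbar(Z)$, at which some trace has a pole.

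The generic representation is defined over a finite extension of $\Qbar(Z)$. So an end gives an action of $\pi$ on a Bruhat--Tits tree, whose edges we give length $1/2$. No point of the tree or of its boundary is fixed by $\pi$, while each loop about a puncture fixes a point. Hence there is an equivariant harmonic map $u$ of finite energy from the universal cover of $X$ to the tree \cite{KS}. Its Hopf differential $q$ is non-zero, holomorphic and integrable. Wherever $q=dz^2$, the map $u$ is $\re z$ followed by an isometric embedding of an interval \cite[\S\S3.3, 4.1]{FW}.

Choose a Galois cover $\overline Y\to\overline X$ on which the local monodromy is unipotent and $q=\omega^2$. The form $\omega$ is holomorphic. Its real part has rational periods, because the tree is simplicial. Let $S$ be the preimage of a non-empty finite set containing the punctures, the zeros of $q$ and the branch points, and choose an invariant triangulation. The deck group acts on $V$ by signs. So for each integral $b\in\mathcal C$, the multicurve $b$ is the preimage of a multicurve on $X$. We call these the multicurves \emph{attached to} the end. Each component has an eigenvalue $x_i\in\mathbb F$ with a pole at the end. We call the $x_i$ \emph{twist eigenvalues} of $Z$, and use them to define twists.

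\begin{proposition}\label{prop:ends}
Let $b$ be attached to an end of $Z$, and let $\widetilde Z$ be the normalization of $Z$ in the field generated by the $x_i$.
\begin{enumerate}[(a)]
\item For all $\sigma$ and $w$, the twist $\tw^b_w$ carries the irreducible representations in $\widetilde Z^\sigma$ at which it is defined into $\Theta_{d_\sigma}$.
\item Suppose that every $Z^\sigma$ is stable under complex conjugation. Then there is a dense open $U\subset Z$ such that, for all $\sigma$ and $i$, we have $|x_i|=1$ above $U^\sigma\cap F_{d_\sigma}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both statements are clear if $d_\sigma=0$, so assume $d_\sigma>0$. Shrink $Z$ so that it is smooth, consists of irreducible representations, and has $x_i^2\neq1$. Then $\widetilde Z$ is a connected component of the \'etale cover of $Z$ which parametrizes all choices of eigenvalues.

The map $u$ sends each chart of $Y$ onto a segment, parametrized by $s$, and this segment lies in an apartment. So for each of finitely many charts we get a basis $e_\pm$ over a finite extension of $\Qbar(\widetilde Z)$. On a smooth model of this extension, the end is a divisor with local equation $\eps$. Conjugate by $\sigma$, and restrict to a disc which is transverse to the divisor at a general point. Neither operation changes the orders of the entries of the transition matrices. So each such disc gives an adapted local system. These discs fill an open set, and their twists are adapted as well. By Proposition \ref{prop:twist} and analytic continuation, for every $g$ and $d$ we have
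\begin{equation}\label{eq:iterate}
\tw_g\widetilde Z^\sigma\subset\Theta_d\ \Longrightarrow\ \tw^b_w\tw_g\widetilde Z^\sigma\subset\Theta_d .
\end{equation}
Taking $g=1$ proves (a).

For a non-empty set $I$ of components of $b$, let $b_I$ be the corresponding multicurve. The function $x_{b_I}$ has a pole, so it is not constant. By \S\ref{ss:twists}, we may choose $U$ so that no $\xi_{b_I}$ vanishes above $U$.

Let $\rho\in U^\sigma\cap F_{d_\sigma}$, and suppose that the set $I$ of indices with $\rho(\delta_i)$ hyperbolic is non-empty. Above $\rho$, complex conjugation inverts exactly the eigenvalues $x_i$ with $i\notin I$. So inverting these eigenvalues carries the component $\widetilde Z^\sigma$ to its complex conjugate $\widetilde Z^{\bar\sigma}$. By (a), we get $\tw_g\widetilde Z^{\bar\sigma}\subset\Theta_{d_\sigma}$, where $g_i=w^{h_i}$ for $i\in I$ and $g_i=w^{-h_i}$ otherwise. Now \eqref{eq:iterate} for $\bar\sigma$ shows that $\tw^{b_I}_{w^2}\rho\in\Theta_{d_\sigma}$.

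For $w>0$ these representations are real, so they lie in the compact set $F_{d_\sigma}$ by Lemma \ref{lem:path}. Their traces are Laurent polynomials in $w$ which are bounded for $w>0$, and hence constant. This contradicts $\xi_{b_I}\neq0$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Small points}
In this subsection $Z$ is as in \S\ref{ss:ends}, has dimension $r>0$, and contains a Zariski dense set of points of $\G$. These points are totally real, so Proposition \ref{prop:ends}(b) applies. Choose a sequence $\rho_n\in Z\cap\G$ which is \emph{generic}, meaning that every proper subvariety contains only finitely many terms.

We use two theorems on heights. First, an irreducible subvariety of a torus which contains a generic sequence of points with height tending to zero is a torsion coset. This is due to Zhang \cite{Zha}, and to Laurent \cite{Lau} for torsion points. Second, let a projective variety over a number field carry an ample line bundle with a semipositive adelic metric. Then the Galois orbits of a generic sequence, whose heights tend to the height of the variety, equidistribute at every place with respect to the normalized curvature measure. This is due to Yuan \cite{Yuan}.

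\begin{lemma}\label{lem:aux}
The proportion of $\sigma$ for which $\rho_n^\sigma\in F_{d_\sigma}$ tends to $1$.
\end{lemma}

\begin{proof}
For large $n$, the remaining conjugates lie in the compact set
\[
B=\bigcup_\sigma\bigcup_{d>d_\sigma}Z^\sigma\cap F_d .
\]
By Proposition \ref{prop:vhs}(2), it is locally contained in an analytic set of dimension less than $r$. By resolution of singularities, there are finitely many holomorphic maps from the closed unit polydisc in $\C^{r-1}$ such that the images of the polydisc of radius $1/2$ cover $B$.

Choose $r$ traces which are algebraically independent on $Z$. Consider the polynomials in them of degree less than $m$ in each variable, with integer coefficients in $[0,e^m]$. There are at least $\exp(m^{r+1})$ of these, and they are bounded by $e^{Cm}$ on $F$ and on the polydiscs. Put $K=\eta m^{1+1/r}$. Their Taylor coefficients of order less than $K$ on the polydiscs, known to within $2^{-K}$, take $\exp(O(K^r))$ values. For small fixed $\eta$ and large $m$, two of the polynomials give the same values. Their difference $P\neq0$ satisfies $|P|\leq e^{-cK}$ on $B$, for a fixed $c>0$.

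For large $n$, the number $P(\rho_n)$ is a non-zero algebraic integer. So the average of $\log|P|$ over the conjugates of $\rho_n$ is non-negative. The proportion of conjugates in $B$ is therefore $O(m/K)$, and this tends to zero as $m\to\infty$.
\end{proof}

By a \emph{monomial} we will mean a root of unity times a product of rational powers.

\begin{proposition}\label{prop:small}
There are multicurves $b_1,\dots,b_r$, attached to ends of $Z$, such that $x=(x_{b_1},\dots,x_{b_r})$ has the following properties.
\begin{enumerate}
\item Every twist eigenvalue of $Z$ is a monomial in $x$.
\item Let $\widetilde Z$ be the normalization of $Z$ in any finite extension containing $x$. Then $x\colon\widetilde Z\to\Gm^r$ is finite and surjective.
\item The preimage in $\widetilde Z^\sigma$ of the unit torus maps into $F_{d_\sigma}$.
\item The preimage in $\widetilde Z$ of every torsion point maps into $\G$.
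\end{enumerate}
\end{proposition}

\begin{proof}
The values of a twist eigenvalue at the $\rho_n$ are algebraic units with uniformly bounded conjugates. By Lemma \ref{lem:aux} and Proposition \ref{prop:ends}(b), a proportion tending to $1$ of these conjugates lie on the unit circle. So their heights tend to zero. By Zhang's theorem, any finite set of twist eigenvalues maps a cover of $Z$ dominantly to a torsion coset.

Choose a maximal algebraically independent family $x$ among the functions $x_b$. Suppose that some trace is not integral over $\Qbar[x^{\pm1}]$. Then it has a pole at a divisorial valuation at which all the coordinates of $x$ are units. This is an end, and for a multicurve $b$ attached to it, $x_b$ has a pole. But $x_b$ is a monomial in $x$ by the first paragraph, which is a contradiction. So all traces are integral over $\Qbar[x^{\pm1}]$. This gives (2), and then (1).

Extend $x$ to a finite morphism from a projective variety to $\mathbb P^r$, and pull back $\mathscr O(1)$ with its canonical metric. The variety has height zero, so Yuan's theorem applies to lifts of the $\rho_n$. At an archimedean place the limit measure is the pullback of Haar measure. Since $x$ is finite and open, its support is the whole preimage of the unit torus. As $F_{d_\sigma}$ is closed, Lemma \ref{lem:aux} gives (3).

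At a finite place, the limit measure charges every point above the Gauss point. The $\rho_n$ are integral, so each trace has absolute value at most $1$ at all these points. The coefficients of its characteristic polynomial over $\Qbar[x^{\pm1}]$ therefore have Gauss norm at most $1$ at every finite place. So the traces are integral over $\overline\Z[x^{\pm1}]$. Now (4) follows from (3) and Proposition \ref{prop:vhs}(3).
\end{proof}

\begin{proposition}\label{prop:laurent}
Every trace on $Z$ is a $\Qbar$-linear combination of monomials in $x$. If $Z$ is an irreducible component of the Zariski closure of $\G$, then for each $b$ attached to an end, $\tw^b_w$ preserves $Z$ and multiplies each coordinate of $x$ by a rational power of $w$.
\end{proposition}

\begin{proof}
We use descending induction on $r$. Let $b$ be attached to an end, with eigenvalues $x_i$ defined on $\widetilde Z$. Let $Z^+\supset Z$ be the closure of the image of the rational map
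\[
\widetilde Z\times\Gm\dashrightarrow M,\qquad(\rho,w)\mapsto\tw^b_w\rho.
\]
By Proposition \ref{prop:ends}(a), it has the same invariants $d_\sigma$ as $Z$.

Consider the pairs $(\rho,w)$ such that $x(\rho)$ and $w$ are torsion, and the order of each $x_i(\rho)^2$ is divisible by two distinct primes. They are Zariski dense, as the $x_i$ are non-constant monomials. For such a pair, $x_i-x_i^{-1}$ is a unit. So $w^{h_iJ_i}$ is a $\overline\Z$-linear combination of $1$ and $\rho(\delta_i)$, and $\tw^b_w\rho$ has integral traces. Moreover $\rho^\sigma\in F_{d_\sigma}$, and each $\rho^\sigma(\delta_i)$ is elliptic. Twisting by the unit circle therefore preserves the invariant Hermitian form. By Proposition \ref{prop:ends}(a) and Lemma \ref{lem:path}, the conjugate $(\tw^b_w\rho)^\sigma$ lies in $F_{d_\sigma}$.

So $\G$ is dense in $Z^+$. By Proposition \ref{prop:ends}(b) and Kronecker's theorem, each twist eigenvalue of $Z^+$ is a root of unity at a Zariski dense set of these points. By Laurent's theorem, its pullback is a monomial in $x$ and $w$.

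If $Z^+\neq Z$ for some $b$, the induction hypothesis shows that the traces of $\tw^b_w\rho$ are combinations of monomials in $x$ and $w$. We then set $w=1$.

Otherwise $Z^+=Z$ for all $b$. This is automatic for a component of the closure of $\G$. Each $x_{b_j}\circ\tw^b_w$ is then a monomial in $x$ and $w$ which equals $x_{b_j}$ at $w=1$. This proves the second assertion. Near a general point, the fields $\xi_{b_1},\dots,\xi_{b_r}$ thus have constant rational coefficients in the coordinates $\log x$. They are linearly independent by \S\ref{ss:twists}. A trace is a Laurent polynomial along each twist, so for large $m$ it is killed by all the operators $\prod_{|k|\leq m}(\xi_{b_j}-k)$. Hence it is a finite sum of joint eigenfunctions, which are multiples of monomials.
\end{proof}

Consequently, for a sufficiently divisible $n$, the torus $T$ with coordinates $x^{1/n}$ is one of the covers $\widetilde Z$ of Proposition \ref{prop:small}. We write $\varphi\colon T\to Z$ for the resulting finite surjection, and $T^1\subset T(\C)$ for the unit torus. We have $\varphi(T_{\mathrm{tors}})\subset\G$ and $\varphi^\sigma(T^1)\subset F_{d_\sigma}$.

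\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:tori}]
By Noetherian induction, it is enough to take an irreducible $Z\subset M$ in which $\G$ is dense, and to find a finite map from a torus whose torsion points map into $\G$ and cover $\G\cap U$, for some dense open $U\subset Z$. This is clear if $Z$ is a point. If $Z$ consists of reducible characters, it follows from Laurent's theorem, because $\chi\oplus\chi^{-1}$ is of geometric origin exactly when $\chi$ is torsion. In the remaining case we use the map $\varphi\colon T\to Z$ above.

We may assume that the eigenvalues $x_i$ of all components of $b_1,\dots,b_r$ are functions on $T$. The fiber product $T\times_ZT$ lies in the set of pairs with $x_i(t')=x_i(t)^{\pm1}$ for all $i$. This set is a finite union of torsion cosets of dimension at most $r$. So each $r$-dimensional component of $T\times_ZT$ is a torsion coset. Choose $U$ to avoid the images of the other components, and to satisfy Proposition \ref{prop:ends}(b) for $b_1,\dots,b_r$.

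Let $\rho\in\G\cap U$, and write $\rho^\sigma=\varphi^\sigma(t_0e^v)$ with $t_0\in T^1$ and $v$ real. Since $\varphi^\sigma$ is real on $T^1$, we have $\overline{\varphi^\sigma(t)}=\varphi^\sigma(1/\bar t)$ for all $t$. As $\rho^\sigma$ is real, the pair $(t_0e^v,t_0e^{-v})$ lies on one of the torsion cosets in $(T\times_ZT)^\sigma$. Then so does $(t_0e^{uv},t_0e^{-uv})$ for every real $u$.

Thus $u\mapsto\varphi^\sigma(t_0e^{uv})$ is a path in $M(\R)$ joining $F_{d_\sigma}$ to $\rho^\sigma$. By Proposition \ref{prop:vhs}(1), we get $\rho^\sigma\in F_{d_\sigma}$ for every $\sigma$. By Proposition \ref{prop:ends}(b) and Kronecker's theorem, the $x_i(\rho)$ are roots of unity. So $\rho$ is the image of a torsion point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
A point of $\G$ with infinite monodromy has a non-unitary conjugate, so its monodromy is Zariski dense. Such a representation is determined up to finitely many choices by its restriction to a subgroup of finite index. Passing to a cover which kills the local monodromy, we may therefore assume that $X$ is proper.

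Suppose the theorem fails. Then the Zariski closure of $\G$ has a positive-dimensional component $Z$ whose general point has Zariski dense monodromy. Fix an end of $Z$, with its closed translation surface $\overline Y$, and an integral $b\in\mathcal C$. Choose a rational $a_0\in V$ so close to $a$ that $b+a_0\in\mathcal C$ and $a_0\wedge b>0$ on every triangle. Let $b'$ be a positive integral multiple of $b+a_0$. Then the $b$-leaves and the $b'$-leaves are transverse, and always cross with the same sign.

We work on $\overline Y$. Let $\delta_i$ and $\delta'_j$ be the cores of $b$ and $b'$, with weights $h_i,h'_j$ and involutions $J_i,J'_j$. Let $y_j$ be the chosen eigenvalue along $\delta'_j$. Enlarge $T$, and then replace $b$ and $b'$ by multiples. By Propositions \ref{prop:small} and \ref{prop:laurent}, we may assume that all these eigenvalues are monomials on $T$, and that both twists act on $T$ as translations by cocharacters. Put $k_j=|b(\delta'_j)|>0$. To leading order at the end, $\tw^b_w$ tensors $\LL$ with $w^b$. The numbers $b(\delta'_j)$ all have the same sign. So, after replacing $w$ by $w^{-1}$ if necessary,
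\begin{equation}\label{eq:kj}
y_j\circ\tw^b_w=w^{k_j}y_j\qquad\text{for all }j.
\end{equation}

\emph{Step 1: at some $t_0\in T^1$, the monodromy along some $\delta'_j$ is non-central and has trace $\pm2$.} Suppose not, and let $\rho$ be the image of a general point of $T^1$. Choose a base point on $\delta'_j$ away from the $\delta_i$. The monodromy of $\tw^b_w\rho$ along $\delta'_j$ is then a matrix of Laurent polynomials in $w$, with exponents in $[-k_j,k_j]$. By \eqref{eq:kj}, its traceless part is
\[
\tfrac12\big(y_jw^{k_j}-y_j^{-1}w^{-k_j}\big)\,J'_j(w).
\]
The scalar factor has $2k_j$ distinct roots, all on the unit circle, and by assumption the traceless part vanishes at each of them. So $J'_j(w)$ does not depend on $w$.

Apply this at base points on the two sides of a crossing with $\delta_i$. We find that $J'_j$ commutes with $w^{h_iJ_i}$, so $J'_j=\pm J_i$ at every crossing. Each component of the intersection of a $b$-cylinder and a $b'$-cylinder contains a crossing of their cores, and these open cylinders cover all but finitely many points of $\overline Y$. So the eigenlines glue to a flat unordered pair of lines. This contradicts Zariski density.

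\emph{Step 2: winding numbers.} By Step 1, $\varphi(t_0)$ is not unitary. So $\varphi(T^1)\subset F_d$ with $d>0$. For small real $u$ and $\theta\in\R/2\pi\Z$, consider the translates $\tw^b_{e^{iu}}\tw^{b'}_{e^{i\theta}}t_0\in T^1$. A principal $\PSL_2(\R)$-bundle over an annulus is trivial, so these characters lift to a real-analytic family of irreducible representations
\[
\rho_{u,\theta}\colon\pi_1(\overline Y)\to\SL_2(\R).
\]

Cut the universal cover of $\overline Y$ into \emph{pieces} along the lifts of the $\delta'_j$. For $u\neq0$, the representation $\rho_{u,\theta}$ is isomorphic to $\tw^{b'}_{e^{i\theta}}\rho_{u,0}$. On a piece $P$, this isomorphism is given by an element $g_P(u,\theta)\in\PSL_2(\R)$, and $\theta\mapsto g_P(u,\theta)$ is a loop based at $1$. For $\gamma\in\pi_1(\overline Y)$, and for a piece $P'$ adjacent to $P$ along a lift of $\delta'_j$, we have
\begin{equation}\label{eq:g}
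g_{\gamma P}=\rho_{u,\theta}(\gamma)\,g_P\,\rho_{u,0}(\gamma)^{-1},\qquad g_P=g_{P'}\exp\big(\theta E(u,0)\big).
\end{equation}
Here $E(u,\theta)=\pm ih'_jJ'_j$ is an elliptic element of $\mathfrak{sl}_2(\R)$. If $y_j(t_0)\neq\pm1$, then $E$ is analytic at $u=0$. Otherwise \eqref{eq:kj} gives
\begin{equation}\label{eq:E}
E=\frac{h'_j}{k_ju}\,\log\big(\pm\rho_{u,\theta}(\delta)\big),
\end{equation}
where $\delta$ is $\delta'_j$ oriented as the boundary of $P$. (To get this sign for all $j$ at once, we may need to replace $\theta$ by $-\theta$.) In both cases $uE$ is analytic. Let $E_0(\theta)$ be its value at $u=0$, which is nilpotent.

Put $B_P=(\partial_\theta g_P)g_P^{-1}$. Then
\[
B_P-B_{P'}=E,\qquad B_{\gamma P}-\operatorname{Ad}\rho(\gamma)B_P=\partial_\theta\rho(\gamma)\,\rho(\gamma)^{-1}.
\]
By irreducibility, the associated homogeneous linear system has only the zero solution, even at $u=0$. So $uB_P$ is analytic as well. Its value $R_P(\theta)$ at $u=0$ satisfies
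\begin{equation}\label{eq:R}
R_P-R_{P'}=E_0,\qquad R_{\gamma P}=\operatorname{Ad}\rho_{0,\theta}(\gamma)R_P .
\end{equation}

Let $m_P\in\Z$ be the winding number of the loop $g_P$ for $u>0$, minus its winding number for $u<0$. By \eqref{eq:g} we have $m_{\gamma P}=m_P$, so $m$ is a function on the finitely many pieces of $\overline Y$. If $R_P\equiv0$, then $g_P$ extends across $u=0$, and $m_P=0$.

The non-zero elliptic and nilpotent elements of $\mathfrak{sl}_2(\R)$ form two half-cones, which we distinguish by a sign. The loop $\exp(\theta E)$ has winding number $2h'_j\operatorname{sgn}E$. Hence
\begin{equation}\label{eq:m}
m_P-m_{P'}=\begin{cases}4h'_j\operatorname{sgn}E_0&\text{if }E_0\not\equiv0,\\0&\text{if }E_0\equiv0.\end{cases}
\end{equation}

\emph{Step 3: the contradiction.} By Step 1 and \eqref{eq:m}, the function $m$ is not constant. So it has a non-zero maximum or a non-zero minimum. Let $\Sigma\subset\overline Y$ be a connected component of the union of the closed pieces on which this value is attained. It is a compact surface with non-empty boundary. Fix a general $\theta$.

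By \eqref{eq:m}, $E_0$ vanishes along the cores in the interior of $\Sigma$, while along all the boundary curves it is non-zero and has the same sign. By \eqref{eq:R}, the elements $R_P$ therefore define a flat section $R$ of $\operatorname{ad}\rho_{0,\theta}$ over $\Sigma$. It is non-zero because $m\neq0$ there. It commutes with the boundary monodromy, which is a non-trivial unipotent up to sign. So $R$ is nilpotent, and $\log(\pm\rho_{0,\theta})$ is a homomorphism $\pi_1(\Sigma)\to\R R$. Its values on the boundary curves must add up to zero. But by \eqref{eq:E} they are non-zero and all have the same sign.
\end{proof}

\section{Some loose ends}

\subsection{Trace fields and abelian schemes}

\begin{proof}[Proof of Corollary \ref{cor}]
For (1), take $k$ to be a field of definition of the maps $\varphi_i$.

For (2), let $\V$ be the first rational cohomology of such an abelian scheme. The real multiplication splits $\V\otimes\C$ into Galois conjugate $\SL_2$-local systems with infinite monodromy. Each of them is irreducible, with Hodge numbers $h^{1,0}=h^{0,1}=1$. So every isomorphism between two such constituents, of the same abelian scheme or of different ones, preserves the Hodge filtration. It follows that $\V$ determines the abelian scheme up to isogeny, and that $\V$ is irreducible, since the abelian scheme is simple. Thus $\V$ is determined by any one of its complex constituents, and Theorem \ref{thm:finite} leaves finitely many choices.
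\end{proof}

\subsection{Higher-dimensional bases}
Theorem \ref{thm:finite} also holds for a smooth projective variety of any dimension. By the Lefschetz theorem, a local system is determined by its restriction to a fixed smooth complete intersection curve. If it is of geometric origin, then this restriction is integral and all its conjugates underlie polarizable variations of Hodge structure. So the restriction is of geometric origin by Proposition \ref{prop:vhs}(3).

\end{document}
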